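\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
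\newcommand{\fM}{\mathfrak{M}}
\newcommand{\oP}{\overline{P}}
\newcommand{\git}{/\!\!/}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{abstract}
When smooth curves degenerate to a curve with planar singularities, their Jacobians degenerate to its compactified Jacobian. A non-planar singularity gives the compactified Jacobian extra components, by results of Rego and Kleiman--Kleppe. Han, Kass and Satriano nevertheless extended the Torelli map over certain curves with axis-like singularities.

We determine exactly when the compactified Jacobian of an integral curve is a limit of Jacobians: this happens if and only if the curve lies on a surface with Du Val singularities. For every other integral curve, its dimension exceeds the genus. We then extend the Torelli map over all reduced curves on Du Val surfaces, as a flat family of projective schemes with ample theta divisors. These schemes are Gorenstein with trivial dualizing sheaf, and they satisfy autoduality.
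\end{abstract}

\title{Limits of Jacobians and curves on Du Val surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

The Torelli map sends a smooth curve $C$ of genus $g$ to the pair $(\Pic^{g-1}(C),\Theta)$. For a singular curve there is a natural candidate for the limit of these pairs, the \emph{canonical compactified Jacobian} $\oP(C)$. It is the moduli space of semistable torsion-free sheaves $F$ of rank one with $\chi(F)=0$, and it contains the locus $\Theta=\{h^0(F)\ne0\}$. When $C$ is integral, semistability is automatic and $\oP(C)$ is the compactified Jacobian of Altman and Kleiman \cite{AK80}.

For stable curves, Alexeev \cite{Ale04} showed that $(\oP(C),\Theta)$ is the limit and that it is a stable semi-abelic pair. Already for a cusp, the semi-abelic limit depends on the smoothing (see \cite{AB12}). The compactified Jacobian is still a flat limit of Jacobians in this case, but the group acting on it has an additive part. The same flatness holds for all planar singularities. This goes back to Altman, Iarrobino and Kleiman \cite{AIK77}, and it underlies a large theory that includes cohomology and autoduality \cite{EGK02, Ari11, MRV19, FPV25}.

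Planarity is the standing hypothesis of that theory. Rego \cite{Reg80} and Kleiman--Kleppe \cite{KK81} proved that for an integral curve with a non-planar singularity, $\oP(C)$ has components containing no line bundle. Two results suggest that these components are sometimes harmless. Kass \cite{Kas12} showed that if the only singularity is non-planar of finite representation type, then there is one extra component and it has dimension $g$. Han, Kass and Satriano \cite{HKS24} extended Alexeev's Torelli map over their quasi-separating axis-like curves. An irreducible curve of this kind may have singularities like the coordinate axes in $3$-space, but not like those in $4$-space. These results lead to the following question.

\begin{question}\label{q:main}
For which singularities is the compactified Jacobian the limit of the Jacobians of nearby smooth curves?
\end{question}

The answer is the following class.

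\begin{definition}\label{def:kleinian}
A point $p$ of a curve $C$ is \emph{Kleinian} if $\widehat\OO_{C,p}$ is a quotient of $\CC[[x,y]]^\Gamma$ for some finite, possibly trivial, subgroup $\Gamma\subset\mathrm{SL}_2(\CC)$. The curve is \emph{Kleinian} if all its points are.
\end{definition}

Equivalently, $C$ lies on a surface in $\PP^3$ with at worst Du Val singularities (Corollary~\ref{cor:surface}). The curve need not be a Cartier divisor on this surface, and it need not be Gorenstein. Examples are all planar singularities, all triple points, and any number of rulings of a quadric cone. The axes in $3$-space are Kleinian, and the axes in $4$-space are not.

Let $\cJ(C)$ be the stack of all torsion-free sheaves of rank one on $C$, and let $\cJ(\cC/S)$ be its relative version. Line bundles form an open substack of dimension $g-1$. If $C$ is integral, then $\cJ(C)$ is a $\mathbb G_m$-gerbe over a disjoint union of copies of $\oP(C)$. Our first main theorem answers Question~\ref{q:main}.

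\begin{theorem}\label{thm:main}
For a connected reduced projective curve $C$ of genus $g$, the following are equivalent.
\begin{enumerate}
\item $C$ is Kleinian.
\item $C$ is smoothable, and for every family $\cC\to S$ with fiber $C$, the morphism $\cJ(\cC/S)\to S$ is flat along $\cJ(C)$.
\item There is a one-parameter smoothing $\cC\to S$ of $C$ such that $\cJ(C)$ lies in the closure of the generic fiber of $\cJ(\cC/S)$.
\item $\dim\cJ(C)=g-1$.
\end{enumerate}
In particular, the compactified Jacobian of an integral curve has dimension $g$ if and only if the curve is Kleinian.
\end{theorem}

So on a Kleinian curve every extra component, with its scheme structure, is part of the limit of Jacobians along every smoothing. Our second main theorem extends the Torelli map over these curves. Write $\Jac(C)$ for the group of line bundles of multidegree zero. It acts on $\oP(C)$, and we write $t_A$ for the action of $A\in\Jac(C)$.

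\begin{theorem}\label{thm:torelli}
Kleinian curves of genus $g$ form a smooth open substack $\cM_g^{\mathrm{Kl}}$ of the stack of curves. The schemes $\oP(C)$ are the fibers of a flat projective family over $\cM_g^{\mathrm{Kl}}$ whose total space has rational singularities, and $\Theta$ is a relatively ample relative effective Cartier divisor. Every fiber $P=\oP(C)$ has the following properties.
\begin{enumerate}
\item $P$ is Gorenstein of pure dimension $g$, and $\omega_P\cong\OO_P$.
\item For $m\ge1$ we have $h^0(P,\OO(m\Theta))=m^g$, and the higher cohomology vanishes.
\item $h^i(P,\OO_P)=\binom gi$ for all $i$.
\item The map $A\mapsto t_A^*\OO(\Theta)\otimes\OO(-\Theta)$ is an isomorphism $\Jac(C)\to\Pic^0(P)$.
\end{enumerate}
\end{theorem}

Over stable curves these are Alexeev's pairs. By pullback, the Torelli map extends as a family of pairs over the Kleinian locus of every modular compactification of $\cM_{g,n}$.

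For a curve that is not Kleinian, one might hope that some closed subscheme of $\oP(C)$ serves as the limit. Our third theorem rules this out for space curves and for complete intersections.

\begin{theorem}\label{thm:dependence}
Let $C$ be an integral curve each of whose singularities has embedding dimension at most three or is a complete intersection. The flat limit of the Jacobians, as a closed subscheme of $\oP(C)$, is the same for all one-parameter smoothings of $C$ if and only if $C$ is Kleinian.
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:main}, the locus in Theorem~\ref{thm:torelli} is optimal among integral curves. We do not claim this for reducible curves, where the excess sheaves may be unstable or may become identified in $\oP(C)$. In particular, \cite{HKS24} also treats quasi-separating axis points with four or more branches, and these are not Kleinian.
\end{remark}

\subsection*{Main techniques: Quot schemes on Du Val surfaces}

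The proof in \cite{AIK77} cuts the Hilbert scheme of $n$ points on a planar curve out of the Hilbert scheme of a smooth surface by $n$ equations. For a curve that is not Gorenstein, the charts of $\cJ(C)$ are instead the schemes $\Quot^n(\omega_C)$ of length $n$ quotients of the dualizing sheaf \cite{AK80}. If $C$ lies on a Du Val surface $X$, then $\omega_C=L/\omega_X$ for a reflexive sheaf $L$ of rank one. Hence $\Quot^n(\omega_C)$ is cut out of $\Quot^n(L)$ by $n$ equations.

The reduction of $\Quot^n(L)$ is locally a Nakajima quiver variety of dimension $2n$, by work of Craw, Gammelgaard, Gyenge and Szendr\H{o}i \cite{CGGS21}. The quotients supported at one singular point are the image of a Lagrangian subvariety, so they have dimension at most $n$. This is exactly the bound needed for the $n$ equations to form a regular sequence. For flatness we also need $\Quot^n(L)$ itself to be reduced, and we prove this by invariant theory.

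For the converse, suppose the ideal of a space curve contains no Du Val equation. We show that all its elements then have order at least $1+a+b$ for one of the weight systems $(1,a,b)=(1,1,1),(1,1,2),(1,2,3)$. Counting arcs of these weights produces too many sheaves.

\subsection*{Outline}
Section~\ref{sec:prelim} collects facts on space curves and the Abel map. Section~\ref{sec:quot} studies Quot schemes on Du Val surfaces, and Section~\ref{sec:flat} deduces flatness. Section~\ref{sec:converse} treats curves that are not Kleinian and proves Theorems~\ref{thm:main} and~\ref{thm:dependence}. Section~\ref{sec:torelli} proves Theorem~\ref{thm:torelli}.

\subsection*{Conventions}
We work over $\CC$. A curve is connected, reduced, projective and of pure dimension one, and its genus $g\ge1$ is the arithmetic genus. Families are flat and proper. Their bases are of finite type, except that a one-parameter smoothing has base $\Spec\CC[[s]]$. Flatness over other bases follows by base change from the stack of curves. A sheaf of rank one has rank one at every generic point. A Du Val surface may be smooth. Rational singularities are normal by definition. They can be detected on completed local rings, and they are unaffected by smooth factors. We write $\ell$ for length.

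\section{Preliminaries}\label{sec:prelim}

\subsection{Space curves}

A \emph{space curve} is a curve of embedding dimension at most three at every point. By general projection, it has an embedding in $\PP^3$ with $H^1(\OO_C(1))=0$. By the Hilbert--Burch theorem, its ideal is locally generated by the maximal minors of an $r\times(r+1)$ matrix $\Phi$, and $\omega_C$ is locally the cokernel of $\Phi$. Every deformation of $\Phi$ gives a flat deformation of the singularity, and all deformations arise in this way \cite{Sch77}. For any curve, the map from its deformations to the deformations of its completed local rings at finitely many points is formally smooth.

\begin{lemma}\label{l:stack}
The stack of space curves is smooth. Outside a closed substack of codimension at least two, its curves are smooth or have a single node. In particular, smooth curves are dense in it.
\end{lemma}

\begin{proof}
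Smoothness follows from the facts above. A versal deformation of a singularity is obtained by adding to $\Phi$ all polynomial matrices up to some large degree. In this family the $1$-jet of the matrix at a variable point of $\mathbb A^3$ is arbitrary. At a non-planar point, either the matrix has corank at least two, which is $6$ conditions, or it has corank one and both local equations vanish to second order, which is $8$ conditions. Hence non-planar curves occur in codimension at least $6-3=3$. For planar singularities the statement is classical.
\end{proof}

\begin{lemma}\label{l:bertini}
Let $C\subset\PP^3$ be a curve and let $N\ge1$. For each singular point $p$, let $f_p$ be an element of the completed ideal of $C$ at $p$. For all $d\gg0$ there is a surface of degree $d$ containing $C$, smooth away from the singular points of $C$, whose equation at each $p$ is congruent to $f_p$ modulo $\fm_p^N$.
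\end{lemma}

\begin{proof}
Put $\mathfrak a=\prod\fm_p^N$. For $d\gg0$ the sheaf $\mathfrak aI_C(d)$ is globally generated and has no $H^1$. So the sections of $I_C(d)$ with the prescribed image in $I_C/\mathfrak aI_C$ form a non-empty affine space, whose directions generate $I_C(d)$ away from the singular points. A general member is smooth off $C$ by Bertini's theorem. To be singular at a given smooth point of $C$ is two independent conditions, so a general member is smooth at all such points.
\end{proof}

\begin{corollary}\label{cor:surface}
Let $\cC\to S$ be a family whose fiber $C$ over $s\in S$ is Kleinian. Over an \'etale neighborhood of $s$ there are embeddings $\cC\subset\cX\subset\PP^3_S$, with $\cX$ a flat family of Du Val surfaces. In particular, being Kleinian is an open condition.
\end{corollary}

\begin{proof}
Embed $C$ in $\PP^3$ with $H^1(\OO_C(1))=0$. At each singular point the completed ideal contains the equation of a Du Val surface. This is clear in embedding dimension two. In embedding dimension three it holds because any two surjections $\CC[[x,y,z]]\to\widehat\OO_{C,p}$ differ by an automorphism. Lemma~\ref{l:bertini} and finite determinacy give a Du Val surface $X\supset C$, of a degree $d$ with $H^1(I_C(d))=0$. The two vanishings allow us to extend first the embedding and then the equation of $X$ over a neighborhood of $s$. Small deformations of Du Val surfaces are Du Val.
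\end{proof}

\begin{example}
Suppose the ideal of a space curve singularity contains an element whose quadratic part has rank at least two. By Lemma~\ref{l:bertini}, the singularity lies on a surface that is smooth or of type $A_n$. This applies to all singularities of embedding dimension three and multiplicity at most four. Indeed, the ideal of a general plane section then contains a pencil of quadratic parts, and a pencil of binary quadrics has a member of rank two. Since the embedding dimension of a curve is at most its multiplicity, all triple points are Kleinian.
\end{example}

\subsection{The Abel map}

For a family of curves, the relative dualizing sheaf is flat and commutes with base change. Taking kernels defines the Abel map $\Quot^n(\omega_{\cC/S})\to\cJ(\cC/S)$ of \cite{AK80}.

\begin{lemma}\label{l:abel}
After twisting by a sufficiently negative power of a relatively ample line bundle, any given point of $\cJ(\cC/S)$ is the image of a point of some $\Quot^n(\omega_{\cC/S})$ at which the Abel map is smooth of relative dimension $n+1-g$.
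\end{lemma}

\begin{proof}
Consider the open substack where $H^0(F)=0$ and $\chi(F)=g-1-n$. By relative duality, the spaces $\Hom(F,\omega_C)=H^1(F)^\vee$ form a vector bundle of rank $n+1-g$ over it. The part of the Quot scheme over this substack is the open set of fiberwise injective homomorphisms. After a sufficiently negative twist, $H^0(F)=0$ and $\sHom(F,\omega_C)$ is globally generated. A general homomorphism is then nonzero at every generic point, hence injective.
\end{proof}

We will use freely that Quot schemes of finite length quotients are local. The completed local ring at a quotient $\bigoplus_pN_p$ is the completed tensor product, over the base, of rings that depend only on the completed stalks at the points $p$.

\section{Quot schemes on Du Val surfaces}\label{sec:quot}

\begin{theorem}\label{thm:quot}
Let $L$ be a reflexive sheaf of rank one on a quasi-projective Du Val surface $X$. Then the scheme $\Quot^n(L)$ has pure dimension $2n$ and rational Gorenstein singularities. The quotients supported at any one point form a subset of dimension at most $n$, and the quotients supported in the smooth locus of $X$ are dense.
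\end{theorem}

For the underlying reduced scheme, the description of the singularities is due to \cite{CGGS21}; see also \cite{CY26} for Hilbert schemes. The passage between a quiver algebra and its corner below is taken from those papers. Lemmas~\ref{l:stabilize} and~\ref{l:corner} supply the scheme structure.

For smooth $X$ the theorem follows from \cite{Fog68, Bri77}. The density assertion follows from the others: the quotients of length $m\ge1$ along the singular points have dimension at most $m+2(n-m)<2n$. By locality, it remains to treat $X=\Spec R$, where $R=\CC[x,y]^\Gamma$ and $\Gamma\neq1$.

\subsection{The McKay quiver}

We recall the standard dictionary; see \cite{CBH98}. The doubled McKay quiver has vertex set $\{0\}\sqcup\Lambda$, where $0$ is the trivial representation and $\Lambda$ is the vertex set of a finite Dynkin diagram. Let $\delta$ be the vector of dimensions of the irreducible representations, $\rho_i$ the preprojective relation at the vertex $i$, and $\Pi$ the preprojective algebra. Then $\Pi$ is Morita equivalent to $\CC[x,y]\rtimes\Gamma$, and $e_0\Pi e_0=R$.

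The reflexive $R$-modules of rank one are the modules $L=e_0\Pi e_j$ with $\delta_j=1$, and their completions are all such modules over $\widehat R$. Fix such a vertex $j$. Over each point $q\in X\smallsetminus\{0\}$ there is one simple $\Pi$-module $S_q$, and it has dimension vector $\delta$. A finite-dimensional $\Pi$-module $M$ is nilpotent if and only if $e_0M$ is supported at the origin.

Let $v$ be a dimension vector with $v_0=n$. Let $Y_v$ be the affine scheme of pairs $(M,u)$, where $M$ is a $\Pi$-module structure on $\bigoplus\CC^{v_i}$ and $u\in e_jM$. We regard $u$ as an arrow from a new vertex $\infty$ to $j$. Put $H_v=\prod_{i\in\Lambda}\GL_{v_i}$. Let $Z$ be the affine scheme of pairs $(N,\varphi)$, where $N$ is an $R$-module structure on $\CC^n$ and $\varphi\in\Hom_R(L,N)$. Setting $N=e_0M$ and $\varphi(a)=au$ defines a $\GL_n$-equivariant morphism
\[
Y_v\git H_v\longrightarrow Z.
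\]

\begin{lemma}\label{l:stabilize}
If $v_0=n$ and $v\ge n\delta$, then extension by zero induces an isomorphism of schemes $Y_{n\delta}\git H_{n\delta}\to Y_v\git H_v$.
\end{lemma}

\begin{proof}
Suppose $\beta=v-n\delta\ne0$, and view $\beta$ as a sum of simple roots $\alpha_i$ with $i\in\Lambda$. Let $\varpi$ be the fundamental weight of $j$, or zero if $j=0$. It is minuscule or zero, so it is minimal among dominant weights, and $\varpi-\beta$ is not dominant. Hence there is $i\in\Lambda$ with
\begin{equation}\label{eq:reflect}
(\beta,\alpha_i)=2v_i-w>\epsilon .
\end{equation}
Here $w$ is the sum of the $v_l$ over the arrows $i\to l$, and $\epsilon$ is $1$ if $i=j$ and $0$ otherwise. In particular $\beta_i>0$. By induction it suffices to compare $v$ with $v-\alpha_i$.

Let $K_m$ be the scheme of triples
\[
A\colon\CC^w\to\CC^m,\qquad B\colon\CC^m\to\CC^w,\qquad u\in\CC^m,
\]
with $AB=0$, and with $u=0$ if $\epsilon=0$. For $m=v_i$ it records the arrows at $i$ and the relation $\rho_i$. It is a product of an affine space and a scheme of complexes, and schemes of complexes are reduced \cite{DS81}. So $K_m\git\GL_m$ is reduced. By the first fundamental theorem, $(x,y)=(BA,Bu)$ embeds it as a closed subscheme of $\operatorname{End}(\CC^w)\times\CC^w$.

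Its points satisfy $x^2=0$ and $xy=0$, and $y=0$ if $\epsilon=0$. We claim that every such pair occurs if $m\ge v_i-1$. The subspace $U=\operatorname{im}x+\CC y$ lies in $\ker x$. Thus $\dim U\le\rk x+\epsilon$ and $\dim U\le w-\rk x$. Adding these and using \eqref{eq:reflect} gives $\dim U\le v_i-1$. Now identify $U$ with a direct summand of $\CC^m$, and take $A=x$, $u=y$, and $B$ the projection onto $U$ followed by its inclusion in $\CC^w$. This proves the claim.

Therefore $K_{v_i-1}\git\GL_{v_i-1}\to K_{v_i}\git\GL_{v_i}$ is an isomorphism. The relations $\rho_l$ with $l\ne i$ are the same polynomials in $x$ and the remaining arrows for both dimension vectors. Imposing them, and taking invariants under the remaining factors of $H_v$, gives the result.
\end{proof}

\begin{lemma}\label{l:corner}
The morphism $Y_{n\delta}\git H_{n\delta}\to Z$ is an isomorphism.
\end{lemma}

\begin{proof}
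Grade all rings by path length. Call a path of positive length \emph{primitive} if it goes from $0$ or $\infty$ to $0$ and its intermediate vertices lie in $\Lambda$. Every path from $0$ or $\infty$ to $0$ factors uniquely into primitive paths. Hence $\CC[Z]$ is the polynomial ring on the matrix entries of the primitive paths, modulo the entries of $\rho_0$ and of the elements $a\rho_ib$. Here $i\in\Lambda$, and $ab$ is a primitive path split at $i$.

Let $E$ be the vector space with basis the cycles of positive length inside $\Lambda$, up to rotation. Before imposing any relations, the $H_v$-invariants of the quiver are generated by the entries of the primitive paths and the traces of these cycles \cite{LP90, Lus98}. The generators satisfy no relation of degree $d\le\min_{i\in\Lambda}v_i$. Indeed, after polarization their monomials are contractions indexed by tuples of permutations, and the permutations of at most $d$ tensor factors of $\CC^{v_i}$ are linearly independent (see \cite{Pro76}).

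Next we find the invariant part of the ideal of $Y_v$. By the Reynolds operator, it is generated by the entries of $\rho_0$ and by contractions of the $\rho_i$, $i\in\Lambda$, with covariants. To list these, apply the description of the invariants to the quiver with an extra loop at $i$, and take the part linear in that loop. We obtain the entries of the $a\rho_ib$, and the traces $\tr(c\rho_i)$, where $c$ is a possibly trivial cycle at $i$ inside $\Lambda$. Thus the natural map
\[
T:=\bigl(\CC[Z]\otimes\Sym E\bigr)\big/\bigl(\tr(c\rho_i)\bigr)\longrightarrow\CC[Y_v]^{H_v}
\]
is bijective in degrees at most $\min_{i\in\Lambda}v_i$. The ring $T$ does not depend on $v$. Letting the $v_i$ grow, Lemma~\ref{l:stabilize} shows that $T\cong\CC[Y_{n\delta}]^{H_{n\delta}}$.

Each term of $c\rho_i$ is a cycle that either stays in $\Lambda$ or passes through $0$. So $\tr(c\rho_i)=\gamma+\tr_N(r)$ for a pair $(\gamma,r)\in E\oplus R$. Suppose that a linear combination of these pairs has the form $(0,r)$. Then $r$ has trace zero on every finite-dimensional $\Pi$-module. Its trace on $S_q$ is $r(q)$, so $r=0$. The relations therefore only eliminate variables, and
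\[
T\cong\CC[Z]\otimes\Sym E',
\]
where $E'\subset E$ is a graded complement to the span of the elements $\gamma$.

The fiber of $\Spec T$ over the origin of $Z$ is $\Spec\Sym E'$. At every point of $Y_{n\delta}$ over the origin the module $M$ is nilpotent, so the traces of all cycles vanish. Since $Y_{n\delta}$ surjects onto $\Spec T$, this forces $E'=0$.
\end{proof}

\subsection{Comparison with a quiver variety}

\begin{proof}[Proof of Theorem~\ref{thm:quot}]
Let $\widetilde Y$ be the scheme-theoretic zero fiber of the moment map for dimension vector $n\delta$ and a one-dimensional framing at $j$. Its points are triples $(M,u,u^*)$, and $Y_{n\delta}$ is the closed subscheme $u^*=0$. Gan and Ginzburg proved that $\widetilde Y$ is reduced \cite[Theorem 1.4.1]{GG06}. They take $j=0$, and tensoring with a character of $\Gamma$ reduces to that case.

Let $\fM_\theta$ be the GIT quotient of $\widetilde Y$ by $\GL_n\times H_{n\delta}$ with respect to the determinant character of $\GL_n$. We choose its sign so that the semistable points of $Z$ are those with $\varphi$ surjective. The scheme $\fM_\theta$ is reduced. By \cite[Theorem 1.2]{BS21}, it is an irreducible normal variety with symplectic singularities, and these are rational and Gorenstein \cite{Bea00}.

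Take $M=S_{q_1}\oplus\dots\oplus S_{q_n}$ with distinct $q_i$, let $u$ be a generator, and let $u^*=0$. This point is stable, because every nonzero submodule of $M$ is nonzero at the vertex $0$. So $\fM_\theta$ has the expected dimension $2n\delta_j-(n\delta,n\delta)=2n$.

The GIT quotient of $Y_{n\delta}$ is a closed subscheme of $\fM_\theta$. By Lemma~\ref{l:corner} it equals the GIT quotient of $Z$ by $\GL_n$, which is $\Quot^n(L)$. This scheme has dimension at least $2n$ and $\fM_\theta$ is integral, so $\Quot^n(L)=\fM_\theta$.

Finally, let $\fM_+$ be the smooth quiver variety defined by the condition that $u$ generates $M$, and let $\fM_0$ be the affine quotient. There are projective morphisms $\fM_+\to\fM_\theta\to\fM_0$. The first is an isomorphism over the stable locus, so it is surjective. A quotient of $L$ supported at the origin is represented by a triple $(M,u,0)$ with $M$ nilpotent, so it maps to $0\in\fM_0$. The fiber of $\fM_+$ over $0$ is Lagrangian \cite[Theorem 5.8]{Nak94}, hence of dimension $n$. This gives the required bound.
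\end{proof}

\section{Flatness over the locus of Kleinian curves}\label{sec:flat}

\begin{theorem}\label{thm:flat}
Let $\cC\to S$ be a family of Kleinian curves of genus $g$. Then $\cJ(\cC/S)\to S$ is flat, with Gorenstein fibers of pure dimension $g-1$. If $S$ is smooth over the stack of curves, then $\cJ(\cC/S)$ has rational singularities.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:abel}, it suffices to prove the same statements for $Q=\Quot^n(\omega_{\cC/S})$, with fibers of dimension $n$. By Corollary~\ref{cor:surface}, we may assume that $\cC$ lies in a family $\cX$ of Du Val surfaces. The ideal $\cI$ of $\cC$ in $\cX$ is flat over $S$. Its restriction $I$ to a fiber $X$ is maximal Cohen--Macaulay, so $\sExt^i(I,\omega_X)=0$ for $i>0$. Hence
\[
\cL=\sHom(\cI,\omega_{\cX/S})
\]
is flat over $S$ and commutes with base change \cite[\S1]{AK80}. Its fibers $L$ are reflexive of rank one. Dualizing the ideal sequence gives
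\begin{equation}\label{eq:adjunction}
0\longrightarrow\omega_{\cX/S}\xrightarrow{\ \sigma\ }\cL\longrightarrow\omega_{\cC/S}\longrightarrow0 .
\end{equation}

\emph{Step 1: $\Quot^n(\cL)$ is flat over $S$.} By the local criterion, we may check this over a local Artinian base $\Spec A$. Write $Y=\Quot^n(\cL)$, and let $Y_0$ be the closed fiber. Flatness means that the surjection
\[
\gr_{\fm_A}A\otimes_\CC\OO_{Y_0}\longrightarrow\gr_{\fm_A}\OO_Y
\]
is injective. At quotients supported in the smooth locus of $X$, the scheme $Y$ is a relative Hilbert scheme of points of a smooth surface, so it is flat. By Theorem~\ref{thm:quot}, these points are dense and $Y_0$ is reduced. The kernel is thus a subsheaf of a free module on a reduced scheme that vanishes on a dense open set. So it is zero.

\emph{Step 2: $Q$ is flat with Gorenstein fibers.} By \eqref{eq:adjunction}, $Q$ is the locus in $\Quot^n(\cL)$ where $\omega_{\cX/S}$ maps to zero in the universal quotient. This is the zero scheme of a section of a vector bundle of rank $n$.

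Let $C$ be a fiber of $\cC$. The length $m$ quotients of $\omega_C$ supported in the smooth locus have dimension $m$. Those supported at a given singular point are also quotients of $L$, so they have dimension at most $m$ by Theorem~\ref{thm:quot}. Hence $\dim\Quot^n(\omega_C)\le n$. Since $\Quot^n(L)$ is Gorenstein of pure dimension $2n$, the $n$ local equations of $Q$ form a regular sequence on each fiber. Together with Step 1, this shows that $Q$ is flat, with Gorenstein fibers of pure dimension $n$.

\emph{Step 3: the total space.} Suppose that $S$ is smooth over the stack of curves. Then $S$ is smooth by Lemma~\ref{l:stack}. A flat family over a smooth base whose fibers have rational singularities has rational singularities \cite{Elk78}. This applies to $\Quot^n(\cL)$.

Fix a point $q\in Q$ over $s\in S$, with quotient $N$. Work on an affine neighborhood of the support of $N$ on which $\omega_{\cX/S}$ is trivial. Then $\sigma$ is the section of $\cL=\sHom(\cI,\OO_\cX)$ given by the inclusion. Choose a finite-dimensional space $V$ of sections of $\cL$ that surjects onto $N$.

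Over $S\times V$, consider the homomorphism $\sigma+v\colon\cI\to\OO_\cX$. It is injective on the fiber over $(s,0)$. Near that fiber, its cokernel therefore defines a flat family $\cC'$ of affine curves, with dualizing sheaf $\cL/(\sigma+v)$. The corresponding Quot scheme $Q'\subset\Quot^n(\cL)\times V$ is defined by $n$ equations that are affine-linear in $v$. Their linear parts are independent at $q$, by the choice of $V$. So $Q'$ is smooth over $\Quot^n(\cL)$ at $(q,0)$, and it has rational singularities there.

The family $\cC$ is versal for the completed local rings of $C$ at the support of $N$, and $\cC'$ restricts to $\cC$ over $S\times0$. Formally at these points, $\cC'$ is therefore the pullback of $\cC$ under a retraction $\widehat{S\times V}\to\widehat S$. A retraction between smooth germs is smooth. Hence $\widehat\OO_{Q',(q,0)}$ is a power series ring over $\widehat\OO_{Q,q}$, and $Q$ has rational singularities at $q$.
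\end{proof}

\section{Curves that are not Kleinian}\label{sec:converse}

Let $p$ be a singular point of a curve $C$, and let $E$ be $\OO_C$ or $\omega_C$. For a subsheaf $F\subset E$ with $E/F$ supported at $p$, put
\[
m(F)=\ell\bigl(\sHom(F,E)/\OO_C\bigr).
\]
The functor $\sHom(-,\omega_C)$ preserves colengths, and $\OO_C=\sHom(\omega_C,\omega_C)$. For an ideal $F$ we have $\sHom(F,\OO_C)=\sHom(F\omega_C,\omega_C)$. Therefore
\begin{equation}\label{eq:m}
m(F)=\ell(\omega_C/F)\ \text{ if }E=\omega_C,\qquad m(F)=\ell(\omega_C/F\omega_C)\ \text{ if }E=\OO_C .
\end{equation}
An \emph{excess family} at $p$ is a variety $W$ parameterizing a flat family of pairwise distinct such subsheaves, with $m(F)<\dim W$ for every member $F$.

\begin{lemma}\label{l:excess}
Let $W$ be an excess family. The twists of its members by line bundles sweep out a subset of $\cJ(C)$ of dimension at least $g$.
\end{lemma}

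\begin{proof}
Let $B$ be the variety of effective divisors $D$ on the smooth locus with a fixed large multidegree, of total degree $d$. Consider the morphism $W\times B\to\cJ(C)$ given by $(F,D)\mapsto F(-D)$. A point of its fiber over $G$ is a pair $(F,D)$ with an isomorphism $G\cong F(-D)$. It is determined by the composite $G\to E$. Since $H^1(\OO_C(D))=0$, Riemann--Roch gives
\[
\dim\Hom(F(-D),E)=1-g+d+m(F)\le d+\dim W-g .
\]
The source has dimension $d+\dim W$, so the image has dimension at least $g$.
\end{proof}

\begin{lemma}\label{l:weights}
Let $p$ be a point of embedding dimension three that is not Kleinian, and write $\widehat\OO_{C,p}=\CC[[x,y,z]]/I$. In suitable coordinates, and for one of the weight systems
\[
(1,a,b)=(1,1,1),\quad(1,1,2),\quad(1,2,3),
\]
every element of $I$ has weighted order at least $1+a+b$.
\end{lemma}

\begin{proof}
By the classification of simple singularities \cite[\S16]{AGV85}, an isolated singularity $f\in\fm^2$ is Du Val in each of the following cases.
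\begin{enumerate}
\item[(A)] The quadratic part of $f$ has rank at least two.
\item[(D)] In some coordinates $f=z^2+h(x,y)$, where $h\in\fm^3$ and its cubic part $h_3$ is neither zero nor a cube.
\item[(E)] In some coordinates $f=z^2+h(x,y)$, where $h\in\fm^3$, the part $h_3$ is a nonzero multiple of $y^3$, and $h$ contains one of the monomials $x^4$, $x^3y$, $x^5$.
\end{enumerate}
These conditions depend only on $f$ modulo $\fm^6$. Every element of $I$ agrees modulo $\fm^6$ with an element of $I$ having an isolated singularity. This follows from Lemma~\ref{l:bertini}, applied after normalizing the other singular points of $C$ and keeping the connected component of $p$. So no element of $I$ satisfies (A), (D) or (E).

If $I\subset\fm^3$, take the weights $(1,1,1)$. Otherwise the quadratic parts of the elements of $I$ form a nonzero linear space of squares, which is one-dimensional. By the splitting lemma we may assume that $f=z^2+h(x,y)\in I$, with $h\in\fm^3$. By Weierstrass division, $I$ is generated by $f$ and by its elements of the form $f'=\alpha z+\beta$ with $\alpha,\beta\in\CC[[x,y]]$. These have no quadratic part, so $\alpha\in\fm^2$ and $\beta\in\fm^3$. For $c\in\CC$,
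\[
f+cf'=(z+c\alpha/2)^2+h^{(c)},\qquad h^{(c)}=h+c\beta-c^2\alpha^2/4 .
\]
If $h_3=0$ and $\beta_3=0$ for every $f'$, take the weights $(1,1,2)$.

Otherwise, replace $f$ by some $f+cf'$ and start again, so that $h_3\ne0$. Since (D) fails, we may assume $h_3=y^3$. For the same reason $y^3+c\beta_3$ is a cube for every $c$. The twisted cubic contains no line, so $\beta_3\in\CC y^3$. Now use the weights $(1,2,3)$. Since (E) fails, $h^{(c)}$ has weighted order at least $6$ for general $c$. The same then holds for $h$, $\beta$ and $\alpha^2$, and hence for $f$ and every $f'$.
\end{proof}

Quotients of length one and two were used in \cite{Reg80, KK81} to prove reducibility. The count of arcs in the next proof follows the idea of characterizing canonical singularities by jets \cite{Mus01}.

\begin{proposition}\label{prop:excess}
If $p$ is not Kleinian, then there is an excess family at $p$.
\end{proposition}

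\begin{proof}
Let $e\ge3$ be the embedding dimension at $p$.

Suppose that $e=3$. Choose coordinates and weights as in Lemma~\ref{l:weights}, and let $m\ge1+a+b$ be the least weighted order of an element of $I$. Consider the smooth arcs $\gamma$ given by
\[
y=\sum_{i=a}^{m-1}c_ix^i,\qquad z=\sum_{i=b}^{m-1}d_ix^i .
\]
The restriction of $I$ to $\gamma$ lies in $(x^m)$, and equality holds for general $(c_a,d_b)$. Let $W$ be the open set of arcs for which equality holds. The subschemes $\gamma\cap C$ have length $m$ and are pairwise distinct. Let $F\subset\OO_C$ be the ideal of one of them. Then $\omega_C/F\omega_C$ is the cokernel of the Hilbert--Burch matrix $\Phi|_\gamma$ over $\CC[[x]]$. Its maximal minors generate $(x^m)$, so this cokernel has length $m$. By \eqref{eq:m},
\[
m(F)=m<2m-a-b=\dim W .
\]

Suppose that $e\ge4$, and let $t=\dim\omega_C/\fm_p\omega_C$. If $t\ge3$, the subsheaves of $\omega_C$ of colength one form an excess family $\PP^{t-1}$. So assume $t\le2$. The subschemes $\xi$ of length two supported at $p$ form a $\PP^{e-1}$, of dimension at least three. Each module $\omega_C\otimes\OO_\xi$ is a direct sum of $t$ modules isomorphic to $\CC$ or $\OO_\xi$.

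If $\OO_\xi$ is not a summand for general $\xi$, then $m(I_\xi)=t\le2$, and the general ideals $I_\xi$ form an excess family. Otherwise $\OO_\xi$ is a quotient of $\omega_C$ for general $\xi$. Such a quotient determines $\xi$, so we get a family of subsheaves $F\subset\omega_C$ of dimension at least three with $m(F)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (i)$\Rightarrow$(ii) follows from Lemma~\ref{l:stack}, Corollary~\ref{cor:surface} and Theorem~\ref{thm:flat}. The generic fiber of a flat family over a discrete valuation ring is dense, which gives (ii)$\Rightarrow$(iii). The generic fiber in (iii) has dimension $g-1$, so the special fiber of its closure has dimension at most $g-1$. This gives (iii)$\Rightarrow$(iv). Finally, (iv)$\Rightarrow$(i) follows from Proposition~\ref{prop:excess} and Lemma~\ref{l:excess}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dependence}]
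If $C$ is Kleinian, every flat limit equals $\oP(C)$ by Theorem~\ref{thm:flat}. Suppose that $p\in C$ is not Kleinian, and let $\cC\to S$ be a versal family for $C$. By the hypothesis on the singularities, we may assume that smooth curves are dense in $S$. Let $\cJ'\subset\cJ(\cC/S)$ be the closure of the part lying over smooth curves. The Picard stack is smooth over $S$, so $\cJ'$ contains every line bundle on every fiber.

If $e=3$, take the excess family of the ideals of the subschemes $\xi=\gamma\cap C$ above. If $e\ge4$, then $p$ is a complete intersection, so $\omega_C$ is free at $p$ and the ideals of the subschemes $\xi$ of length two form an excess family. We claim that each pair $(C,\xi)$ has a deformation over $\CC[[s]]$ in which $\xi$ becomes reduced.

It suffices to construct the deformation formally at $p$, since it then extends to a formal deformation of $C$, which is algebraizable. Choose coordinates in which $\xi$ lies on the $x$-axis, taking this axis to be $\gamma$ if $e=3$. In that case, row and column operations over $\CC[[x]]$ bring $\Phi|_\gamma$ to the form $(\operatorname{diag}(x^{a_i})\mid0)$, with $\sum a_i=m$. Add to the diagonal entries of $\Phi$ the polynomials that turn each $x^{a_i}$ into a product of $a_i$ factors $x-cs$, using $m$ distinct constants $c$ in all. The deformed curve contains the $m$ points $x=cs$ of the axis. In the complete intersection case, each equation $f_i$ restricts to some $x^2u_i(x)$ on the axis, and we replace $f_i$ by $f_i-sxu_i(x)$. This proves the claim.

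On a reduced curve, the ideal of a reduced finite subscheme is a limit of ideals of smooth points. Line bundles on $C$ extend over any deformation. So the claim shows that $\cJ'$ contains all twists of the ideals $I_\xi$ by line bundles. Lemma~\ref{l:excess} now shows that the points of $\oP(C)$ coming from $\cJ'$ form a set of dimension at least $g+1$. Each of them lies in the flat limit for some one-parameter smoothing, and each flat limit has dimension $g$. Hence the limits do not all have the same support.
\end{proof}

\section{Extending the Torelli map}\label{sec:torelli}

By Lemma~\ref{l:stack} and Corollary~\ref{cor:surface}, $\cM_g^{\mathrm{Kl}}$ is a smooth open substack of the stack of curves. Throughout this section, $f\colon\cC\to S$ is a projective family over a connected affine scheme that is smooth over $\cM_g^{\mathrm{Kl}}$. Our constructions are canonical, so they descend to the stack.

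\subsection{The family of pairs}

For a union $Y$ of components of a curve $C$, let $F_Y$ be the restriction of $F$ to $Y$ modulo torsion. A sheaf $F\in\cJ(C)$ with $\chi(F)=0$ is \emph{semistable} if $\chi(F_Y)\ge0$ for all $Y$. This is semistability in Simpson's sense for every polarization. Having rank one is an open and closed condition on families of torsion-free sheaves.

Simpson's construction \cite[Theorem 1.21]{Sim94} therefore presents the open substack $\cJ^{ss}\subset\cJ(\cC/S)$ of these sheaves as $[U/\GL_N]$, with a projective good quotient
\[
\pi\colon\oP=U\git\GL_N\longrightarrow S .
\]
Taking invariants commutes with base change, so the fibers of $\pi$ are the schemes $\oP(C)$. By Theorem~\ref{thm:flat}, $U$ is flat over $S$ and has rational singularities. The invariants form a direct summand, so $\pi$ is flat, and $\oP$ has rational singularities by Boutot's theorem \cite{Bou87}. Since the generic fiber is integral, $\oP$ is a normal Cohen--Macaulay variety. The relative Jacobian $G\to S$, whose fibers are the groups $\Jac(C)$, preserves semistability and acts on $\oP$.

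The line bundle $\det R\Gamma(F)^{-1}$ on $\cJ^{ss}$ has a canonical section $\theta$, which vanishes exactly where $h^0(F)\ne0$. A polystable sheaf is a sum of pairwise non-isomorphic stable sheaves $F_i$. The scalars on $F_i$ act on $\det R\Gamma(F)$ with weight $\chi(F_i)=0$. So the line bundle and its section descend to $\oP$ \cite[Theorem 10.3]{Alp13}. Let $\Theta$ be the zero scheme of the descended section.

The next lemma is due to Beauville \cite{Bea77} for line bundles on nodal curves.

\begin{lemma}\label{l:rado}
Let $F$ be a semistable sheaf on a curve $C$. Then $H^0(F\otimes A)=0$ for some $A\in\Jac(C)$.
\end{lemma}

\begin{proof}
Let $D$ be an effective divisor on the smooth locus, of large degree $d_i$ on each component $C_i$. Then $V=H^0(F(D))$ has dimension $\deg D$ and surjects onto every $H^0(F_Y(D))$. The evaluations at the smooth points of $C$ lying on $Y$ therefore span a subspace of $V^\vee$ of dimension
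\[
\chi(F_Y)+\deg_YD\ \ge\ \deg_YD .
\]
Rado's theorem \cite{Rad42} says that a finite family of subsets of a vector space has a linearly independent system of representatives if any $k$ of the subsets span a space of dimension at least $k$. Apply it to the sets of evaluations on the $C_i$, with the $i$th set repeated $d_i$ times. We get a divisor $D'$ of the same multidegree as $D$ whose points impose independent conditions on $V$. Take $A=\OO_C(D-D')$.
\end{proof}

\begin{proposition}\label{prop:theta}
The subscheme $\Theta\subset\oP$ is a relatively ample relative effective Cartier divisor.
\end{proposition}

\begin{proof}
Both assertions can be checked on a fiber. The connected group $\Jac(C)$ preserves each irreducible component of $\cJ^{ss}(C)$. By Lemma~\ref{l:rado}, $\theta$ does not vanish identically on any component. Since $\cJ^{ss}(C)$ is Cohen--Macaulay, $\theta$ is a non-zero-divisor on it, and hence on $\oP(C)$.

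Let $\OO_C(1)$ be the polarization, of degree $d$, and put $\lambda_k=\det R\Gamma(F(k))$. Simpson's quotient is polarized by a power of $\lambda_l^{dm}\otimes\lambda_m^{-dl}$, where $l\gg m\gg0$. Writing $\OO_C(1)$ as a divisor on the smooth locus shows that $\lambda_k\cong\lambda_0\otimes\nu^k$ for a line bundle $\nu$. So $\lambda_l^{dm}\otimes\lambda_m^{-dl}\cong\lambda_0^{-d(l-m)}$, which is a positive power of $\OO(\Theta)$.
\end{proof}

\subsection{Properties of the fibers}

The use of Koll\'ar's theorems below follows Matsushita's work on Lagrangian fibrations \cite{Mat05}. Working over a versal family is the method of \cite{Ari11, MRV19}, and rational singularities of a total space were used to prove autoduality in \cite{Kas15}.

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
It remains to prove (i)--(iv). Let $S_1\subset S$ be the open set of curves that are smooth or have a single node. By Lemma~\ref{l:stack}, its complement has codimension at least two.

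(i) We use the description of the fibers over $S_1$ in \cite{Ale04}. If $C$ is irreducible, the line bundles form a dense open $\Jac(C)$-torsor in $\oP(C)$. If $C=C_1\cup C_2$, then $\oP(C)=\Pic^{g_1-1}(C_1)\times\Pic^{g_2-1}(C_2)$ is itself a torsor. Since $\pi$ is flat, it follows that $\oP$ is a $G$-torsor over $S_1$ outside a closed subset of codimension at least two. On this torsor $\Omega^1_{\oP/S}\cong\pi^*f_*\omega_{\cC/S}$. The sheaf $\omega_{\oP/S}$ is reflexive and $\oP$ is normal, so
\[
\omega_{\oP/S}\cong\pi^*\det f_*\omega_{\cC/S}.
\]
The morphism $\pi$ is flat with Cohen--Macaulay fibers of pure dimension $g$. Restricting to a fiber gives (i). After shrinking $S$, we may assume that $\omega_{\oP}$ and $\omega_{\oP/S}$ are trivial.

(ii) The variety $\oP$ has rational Gorenstein, hence canonical, singularities. Relative Kawamata--Viehweg vanishing gives $R^i\pi_*\OO(m\Theta)=0$ for $i>0$ and $m\ge1$. By flatness and base change, the higher cohomology vanishes on every fiber and $h^0$ is constant. It equals $m^g$ for a smooth curve.

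(iii) Put $\cR^i=R^i\pi_*\OO_{\oP}\cong R^i\pi_*\omega_{\oP}$. Since $\oP$ has rational singularities, we may apply Koll\'ar's torsion-freeness and decomposition theorems \cite[I, Theorem 2.1; II, Theorem 3.1]{Kol86} to a resolution. They show that each $\cR^i$ is torsion-free and that $R\pi_*\OO_{\oP}\cong\bigoplus\cR^i[-i]$. Duality gives
\[
R\sHom(R\pi_*\OO_{\oP},\OO_S)\cong R\pi_*\OO_{\oP}[g].
\]
Hence $\sExt^j(\cR^i,\OO_S)$ is a direct summand of $\cR^{g+j-i}$. For $j>0$ it is a torsion sheaf, so it vanishes. As $S$ is smooth, all the $\cR^i$ are locally free, and so they commute with base change. Their ranks are $\binom gi$, as one sees on a smooth curve.

(iv) By (iii), $\pi$ is cohomologically flat, so $\Pic_{\oP/S}$ is an algebraic space \cite[Theorem 7.3]{Art69}. The formula in (iv) defines a morphism $\phi\colon G\to\Pic_{\oP/S}$. It is a homomorphism on each fiber. Indeed, for $A=\OO_C(\sum n_ix_i)$ with $x_i$ smooth points, the pullback of $\phi(A)$ to $\cJ^{ss}(C)$ is $\bigotimes(F|_{x_i})^{-n_i}$, and pullback from a good quotient is injective on Picard groups.

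The differential of $\phi$ along the zero section is a map $R^1f_*\OO_\cC\to\cR^1$ of vector bundles of rank $g$. It is an isomorphism over $S_1$. For curves of compact type this holds because $\Theta$ is a principal polarization, and for irreducible nodal curves it is the autoduality theorem of \cite{EGK02}. The complement of $S_1$ contains no divisor, so the differential is an isomorphism everywhere.

Thus $\phi$ is \'etale on each fiber and maps $\Jac(C)$ onto $\Pic^0(\oP(C))$. Since $G$ is flat over $S$, the morphism $\phi$ is \'etale, and so $\phi^{-1}(0)$ is \'etale over $S$. An element $A$ of the kernel on a fiber therefore extends, \'etale locally on $S$, to a section of $\phi^{-1}(0)$. This section is trivial on all smooth curves, so $h^0(C,A)\ne0$ by semicontinuity. A line bundle of multidegree zero with a nonzero section on a connected reduced curve is trivial. Hence the kernel is trivial on every fiber, which proves (iv).
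\end{proof}

\end{document}
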